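\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ex}{\mathop{{}\mathbb{E}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\rank}{\mathrm{rank}}

\begin{document}
\title{Explicit Linear Dispersers for Arbitrary Sets via Dimension Expanders, with Applications to Blocking Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A lossless rank disperser is a list of linear maps $\F_q^k\to\F_q^r$ such that every $r$-dimensional subspace is mapped injectively by one of them. We show that, at the cost of a polynomial factor, subspaces can be replaced by arbitrary sets. Over every fixed finite field, including $\F_2$, we construct $\poly(k)$ linear maps such that every $T\subseteq\F_q^k$ has an image of size at least $\min\{|T|,q^r\}/\poly(k)$ under one of them.

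This gives linear dispersers whose seed length and entropy loss are both $O(\log k)$. It also gives explicit sets of size $\poly(k)\,q^s$ that meet every sumset of two sets of density $q^{-s}$, and in particular every affine subspace of codimension $s$.

The construction combines dimension expanders, the polynomial Freiman--Ruzsa theorem, and a network that sorts information. We also prove that the function-field method cannot reach small fields: if it certifies a lossless rank extractor of size $n$ with $k\ge 2r$, then $q+1>r/(1+\log_q n)$.
\end{abstract}

\section{Introduction}

Linear-algebraic pseudorandomness asks for short lists of linear maps that treat every subspace as a random map would. The theory of randomness extractors asks the same for arbitrary sets, and usually pays for the generality with nonlinear maps. This paper shows that linear maps over a fixed field can handle arbitrary sets with only polynomial overhead.

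\paragraph{Rank extractors and dispersers.}
A list $\mathcal E$ of $n$ matrices in $\F_q^{r\times k}$ is a \emph{$(k,r,L)$ weak lossless rank extractor} if, for each $M\in\F_q^{k\times r}$ of rank $r$, at most $L$ of the products $EM$ are singular. When $L<n$, it is a \emph{$(k,r)$ lossless rank disperser}. Random lists of size $O(r(k-r))$ are dispersers over every finite field. The first explicit constructions \cite{GR08,FS12} need $q>k$.

Guo, Raj, Shangguan, and Zhang \cite{GRSZ26} used function fields to reduce the field size to $\poly(r)$. Cohen, Doron, and Goldgraber \cite{CDG26} reached every $q>r$. Over $\F_2$, the dispersers of \cite{GRSZ26} have size exponential in $r$. The last two open problems of that paper ask for subexponential behavior over fields of constant size.

\paragraph{Linear maps on arbitrary sets.}
For an arbitrary $T\subseteq\F_q^k$, the natural goal is a map $E$ in the list with $|E(T)|$ close to $\min\{|T|,q^r\}$. A universal hash family achieves this by the leftover hash lemma, but it has exponentially many members. A union bound does not produce a short list, because there are doubly exponentially many sets.

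The linear extractors of Raz, Reingold, and Vadhan \cite{RRV02} recover all the entropy with $2^{O(\log^3k)}$ maps. The linear version \cite{Che10} of the condenser of Guruswami, Umans, and Vadhan \cite{GUV09} uses polynomially many maps, but its output is longer than the entropy by a constant factor. Ta-Shma, Umans, and Zuckerman \cite{TUZ07} obtain dispersers with logarithmic seed length and entropy loss, but their maps are nonlinear. We know of no published linear construction, explicit or not, with both of these properties.

\paragraph{Blocking sets.}
An \emph{affine $s$-blocking set} meets every affine subspace of $\F_q^k$ of codimension $s$. A \emph{strong $s$-blocking set} in $\mathrm{PG}(k-1,q)$ meets every projective subspace of codimension $s$ in a spanning set. Both have minimum size $\poly(k)\,q^s$. For constant $q$, the best explicit bound in \cite{GRSZ26} is $kq^{(2+o(1))s}$, obtained from small-bias sets.

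An affine subspace of codimension $s$ is a sumset of two sets of density $q^{-s}$, so one may ask for a set that meets all such sumsets. Alon \cite{Alo07} raised the corresponding existence question for Cayley sum graphs. Small-bias sets again give the exponent $2s$.

\subsection{Main Results}

Except in Theorem~\ref{thm:barrier} and its proof, $q$ is a fixed prime power and constants may depend on it. A list is \emph{explicit} if it can be computed deterministically in time polynomial in $k$ and the stated bound on its size.

\begin{theorem}\label{thm:main}
There is a constant $C$ with the following property. For all $k\ge2$ and $1\le r\le k$, there is an explicit list $\mathcal E\subseteq\F_q^{r\times k}$ of size at most $k^C$ such that, for any two sets $T_1,T_2\subseteq\F_q^k$, some $E\in\mathcal E$ satisfies
\[
|E(T_i)|\ \ge\ k^{-C}\min\{|T_i|,q^r\}\qquad(i=1,2).
\]
\end{theorem}

Treating two sets at once costs nothing in the proof, and it is needed for sumsets.

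\begin{corollary}[Linear dispersers]\label{cor:disp}
Let $k\ge2$, $1\le r\le k$, and $0<\eps<1$. There is an explicit list of $(k/\eps)^{O(1)}$ matrices in $\F_q^{r\times k}$ such that, for any two sets $T_1,T_2$ of size at least $(k/\eps)^{C'}q^r$, some member $E$ satisfies $|E(T_i)|\ge(1-\eps)q^r$ for $i=1,2$. Here $C'$ is a constant.
\end{corollary}

\begin{corollary}[Blocking all sumsets]\label{cor:sum}
For $k\ge2$ and $1\le s\le k$, there is an explicit union of subspaces $B\subseteq\F_q^k$, of size at most $k^{O(1)}q^s$, that meets $T_1+T_2$ whenever $|T_1|,|T_2|\ge q^{k-s}$.
\end{corollary}

This is optimal up to the factor $k^{O(1)}$, since $B$ must meet all $q^s$ cosets of a subspace of codimension $s$. Specializing to subspaces answers the last two problems of \cite{GRSZ26}.

\begin{corollary}\label{cor:rank}
For $1\le r<k$, there is an explicit $(k,r,L)$ weak lossless rank extractor over $\F_q$ of size $n\le k(2r)^{O(1)}$ with $1-L/n\ge(2r)^{-O(1)}$. Hence there are explicit strong $s$-blocking sets in $\mathrm{PG}(k-1,q)$ of size $k(2s)^{O(1)}q^s$.
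\end{corollary}

Our second theorem explains why the proof does not use curves. The function-field constructions of \cite{GRSZ26} evaluate a matrix $E$ of functions at rational places, and bound $L$ by the degree of $\det(EM)$. We show that this degree is always large.

\begin{theorem}\label{thm:barrier}
Let $F$ be a function field with constant field $\F_q$ and $N\ge1$ rational places. Let $k\ge2r$ and $E\in F^{r\times k}$. Suppose that $D$ is a divisor with $0\ne\det(EM)\in\mathcal L(D)$ for every $M\in\F_q^{k\times r}$ of rank $r$. Then $d=\deg D$ is positive, and
\[
d\ \ge\ \frac{rN}{(q+1)(1+\log_q d)}.
\]
\end{theorem}

With $n\le N$ evaluation places, the bound $L\le d$ is useful only if $d<n$. This forces $q+1>r/(1+\log_qn)$, whichever curve and functions are chosen. Over $\F_2$, it forces $n$ to be exponential in $r$.

\paragraph{What is not proved.}
Theorem~\ref{thm:main} supplies one good map, and hence only an inverse-polynomial fraction of good maps. It therefore falls short of an extractor with logarithmic seed that outputs all the entropy. The exponent $C$ is large. The factor-$s$ gap between the known bounds for blocking sets is not addressed.

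\subsection{Technical Overview}

Fix $T$ and a point $x\in T$. We repeatedly apply invertible linear maps, and track how many points of $T$ agree with $x$ on each prefix of the coordinates. The aim is to move the information in $x$ into the first $r$ coordinates. Each of $O(\log k)$ layers offers a constant number of choices, so there are polynomially many outcomes.

\paragraph{A weak comparator.}
For two blocks $(a,b)$, we find a constant number of projections that cannot all be small on a large set. The idea of combining dimension expanders with the polynomial Freiman--Ruzsa theorem for this purpose is due to Li and Zhong \cite{LZ24}, who used it to build linear somewhere condensers. We need a version whose gain is proportional to the distance of the entropy from either extreme.

\paragraph{Amplification.}
A row of weak comparators behaves like an asymmetric exclusion process. The exponential change of variables that G\"artner \cite{Gar88} used for that process turns our guarantee into a linear inequality. A constant number of sweeps then sorts an interval almost perfectly.

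\paragraph{The network.}
We apply these sorters in parallel at all dyadic distances from the target position, while shrinking the innermost scale. This pipelining comes from the sorting network of Ajtai, Koml\'os, and Szemer\'edi \cite{AKS83}. It leaves an entropy loss of $O(\log^2k)$. A second pass confines almost all of this loss to a window of polylogarithmic length, where we run the first network again.

\section{Preliminaries and Notation}

Write $y_+=\max\{y,0\}$. We use three known theorems.

\begin{theorem}[Dimension expanders \cite{BY13,DS11}]\label{thm:BY}
There are absolute constants $c_0>0$ and $d_0$ such that, for every field $\F$ and every $N$, there are explicit matrices $A_1,\dots,A_{d_0}\in\F^{N\times N}$ with $\dim(V+\sum_iA_iV)\ge(1+c_0)\dim V$ for all subspaces $V$ of dimension at most $N/2$.
\end{theorem}

\begin{theorem}[Balog--Szemer\'edi--Gowers and Pl\"unnecke; see {\cite[Theorem~2.29 and Section~6.5]{TV06}}]\label{thm:BSG}
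Let $U,V$ be subsets of an abelian group, each of size at most $K$. Suppose that $\Gamma\subseteq U\times V$ has at least $K^2/L$ elements and $|\{a+b:(a,b)\in\Gamma\}|\le K$. Then some $U'\subseteq U$ satisfies $|U'|\ge(2L)^{-O(1)}K$ and $|U'+U'|\le(2L)^{O(1)}K$.
\end{theorem}

\begin{theorem}[Polynomial Freiman--Ruzsa \cite{GGMT}]\label{thm:PFR}
If a nonempty set $U\subseteq\F_q^N$ satisfies $|U+U|\le L|U|$, then $U$ is covered by $(2L)^{O(1)}$ cosets of an additive subgroup $H$ with $|H|\le|U|$.
\end{theorem}

We need dimension expansion for invertible maps, for additive subgroups, and at all sizes.

\begin{lemma}\label{lem:exp}
There is a constant $c>0$ such that, for every $N$, there is an explicit list $\mathcal A\subseteq\GL_N(\F_q)$ containing $I$, of length independent of $N$, with the following property. For every additive subgroup $H$ of $G=\F_q^N$,
\[
\max_{A\in\mathcal A}\frac{|H+AH|}{|H|}\ \ge\ \min\Big\{|H|,\frac{|G|}{|H|}\Big\}^{c}.
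\]
\end{lemma}

\begin{proof}
Put $\delta_A(H)=\log_q(|H+AH|/|H|)$. For a subspace $V$, this is the rank of the induced map $V\to G/V$. It is therefore subadditive in $A$, and $\delta_A(V)=\delta_{A^{\mathsf T}}(V^\perp)$.

Start with the matrices of Theorem~\ref{thm:BY} and their transposes. Each singular one can be written as $P\Sigma Q$, with $P,Q$ invertible and $\Sigma$ diagonal with a zero on the diagonal. If $Z$ is the cyclic shift, then $\det(\Sigma+Z)=\pm1$. Replace the matrix by $P(\Sigma+Z)Q$ and $PZQ$, whose difference it is. Finally, add all nonzero scalars and pad the list with copies of $I$. For some constant $c'>0$, every subspace $V$ now satisfies
\[
\max_A\delta_A(V)\ge c'\min\{\dim V,N-\dim V\}.
\]

Let $\delta=\max_A\delta_A(H)$ and $V=\sum_{t\in\F_q^\times}tH$. Then $|V|\le q^{q\delta}|H|$, and
\[
\frac{|V+AV|}{|V|}\le\frac{|V+AH|}{|V|}\cdot\frac{|AV|}{|AH|}\le q^{(q+1)\delta}.
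\]
Hence $(q+1)\delta\ge c'\big(\min\{\log_q|H|,N-\log_q|H|\}-q\delta\big)$, which proves the lemma.
\end{proof}

\paragraph{Information at a point.}
Let $T$ be a nonempty set of vectors, and let $X$ be uniform on $T$. For $x\in T$ and linear maps $U,Y$, define
\[
h(Y\mid U)=-\log_q\Pr[YX=Yx\mid UX=Ux].
\]
This is a nonnegative function of $x$. It satisfies the chain rule exactly, and it depends only on the kernels of $U$ and $Y$.

Call $\xi:T\to[0,\infty)$ \emph{light} if $\ex_xe^{\xi(x)/C}\le2$ for a constant $C$ that does not depend on $T$ or on any dimension. A light function has mean $O(1)$, and it exceeds $C\ln(2/\delta)$ with probability at most $\delta$. A sum of boundedly many light functions is light. If $\ex_xq^{\zeta(x)}=O(1)$, then $\zeta_+$ is light by Jensen's inequality.

\begin{lemma}\label{lem:light}
If $Y$ has $m$ rows, then $(h(Y\mid U)-m)_+$ is light. For every linear map $U'$, the function $(h(Y\mid U,U')-h(Y\mid U))_+$ is light.
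\end{lemma}

\begin{proof}
We have $\ex q^{h(Y\mid U)}\le q^m$. Also,
\[
\ex q^{h(Y\mid U,U')-h(Y\mid U)}\le\sum_{u,u',y}\Pr[UX=u,\,U'X=u']\,\Pr[YX=y\mid UX=u]=1.\qedhere
\]
\end{proof}

\section{A Constant Number of Projections}

Let $G=\F_q^N$. In this section, a \emph{projection} is one of the maps $G^2\to G$ sending $(a,b)$ to $a$, to $b$, or to $a+Ab$ with $A\in\mathcal A$. The next lemma is a two-sided variant of the argument in \cite{LZ24}.

\begin{lemma}\label{lem:proj}
There is a constant $c_1\in(0,1]$ such that the following holds for $1\le K\le|G|$. If every projection of $\Gamma\subseteq G^2$ has size at most $K$, then
\[
|\Gamma|=O\big(K^2\min\{K,|G|/K\}^{-c_1}\big).
\]
\end{lemma}

\begin{proof}
We may write $|\Gamma|=K^2/L$ with $L\ge1$. Say that $y\gtrsim z$ if $y\ge(2L)^{-O(1)}z$. Delete all pairs whose first coordinate occurs in fewer than $K/(2L)$ pairs. At least $K^2/(2L)$ pairs remain.

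Apply Theorems~\ref{thm:BSG} and~\ref{thm:PFR} to the remaining pairs. We obtain a subgroup $H$ with $K\ge|H|\gtrsim K$, and a coset of $H$ containing $\gtrsim K$ of the surviving first coordinates. Let $\Gamma'$ consist of the pairs whose first coordinate is in this coset. Then $|\Gamma'|\gtrsim K^2$.

Split $\Gamma'$ into parts $\Gamma_j$ according to the coset of $H$ containing $b$. Suppose that $b$ takes $\beta_j$ values on $\Gamma_j$, and that $a+b$ takes $\sigma_j$ values. Different parts use disjoint values, so $\sum_j\beta_j\le K$ and $\sum_j\sigma_j\le K$. Since $|\Gamma_j|\le\beta_j\sigma_j$, Cauchy--Schwarz gives $\sum_j|\Gamma_j|^{1/2}\le K$. Hence some part satisfies $|\Gamma_j|\ge(|\Gamma'|/K)^2\gtrsim K^2$.

This part lies in one coset of $H\times H$. On that coset, the fibers of $a+Ab$ have size $|H|^2/|H+AH|$. Therefore, for every $A\in\mathcal A$,
\[
\frac{|H+AH|}{|H|}\le\frac{K|H|}{|\Gamma_j|}\le(2L)^{O(1)}.
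\]
Lemma~\ref{lem:exp} and $K\ge|H|\gtrsim K$ now give $\min\{K,|G|/K\}\le(2L)^{O(1)}$.
\end{proof}

\begin{lemma}\label{lem:point}
Let $U$ be a linear map, and let $Y$ be a linear map into $G^2$. Put $u^*=\min\{N,\max_\pi h(\pi Y\mid U)\}$, where $\pi$ ranges over the projections. Then there is a light $\xi$ with
\[
h(Y\mid U)\le2u^*-\tfrac{c_1}2\min\{u^*,N-u^*\}+\xi.
\]
\end{lemma}

\begin{proof}
Condition on $UX$. For an integer $0\le\kappa\le N$, put $m_\kappa=\min\{\kappa,N-\kappa\}$. Let $\Gamma_\kappa$ be the set of values of $YX$ at which $\lceil u^*\rceil=\kappa$. Every projection of $\Gamma_\kappa$ has size at most $q^\kappa$. This is trivial for $\kappa=N$, and for $\kappa<N$ each projected value has probability at least $q^{-\kappa}$. By Lemma~\ref{lem:proj},
\[
\ex q^{h(Y\mid U)-2u^*+\frac{c_1}2\min\{u^*,N-u^*\}}
\le q^3\sum_\kappa|\Gamma_\kappa|\,q^{-2\kappa+c_1m_\kappa/2}
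=O\Big(\sum_\kappa q^{-c_1m_\kappa/2}\Big)=O(1).\qedhere
\]
\end{proof}

\section{Sorting the Information in an Interval}

We now work in $\F_q^{2R}$, with coordinates indexed by $-R<i\le R$. A \emph{state} is a matrix $g\in\GL_{2R}(\F_q)$. Given $T$, a point $x\in T$, and a state $g$, define for each \emph{cut} $p\in\{-R,\dots,R\}$
\[
\phi(p)=\log_q\big|\{x'\in T:(gx')_i=(gx)_i\text{ for all }i\le p\}\big|.
\]
For $a<b$, the difference $\phi(a)-\phi(b)$ is the information in the coordinates $(a,b]$ given the earlier ones.

An \emph{operation on $(a,b]$} replaces those coordinates of $gx$ by an invertible linear function of them. It leaves $\phi(p)$ unchanged for $p\le a$ and for $p\ge b$. We write $\phi'$ for the values after an operation.

Throughout this section, $x$ is fixed and $\ex$ refers to the random choice of the operation. The symbol $\xi$ denotes a light function, which may be enlarged from one line to the next. It depends on $T$, the initial state, and the interval, but not on the random choice.

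\paragraph{Construction.}
A \emph{gate} acts on two consecutive blocks $(a,b)\in G^2$. It chooses $A\in\mathcal A$ uniformly, and then replaces $(a,b)$ by one of $(a,b)$, $(b,a)$, and $(a+Ab,b)$, chosen uniformly.

A \emph{sorter} acts on $\ell$ consecutive blocks of length $N$. It performs $t_0$ sweeps. Each sweep applies one gate to every adjacent pair of blocks, in order, with independent choices. The constants $\ell$ and $t_0$ are fixed below. The \emph{seed} of the sorter, meaning the list of all its choices, ranges over a set of constant size that does not depend on $N$.

\paragraph{Analysis.}

\begin{lemma}\label{lem:gate}
There is a constant $\lambda>0$ such that the following holds with $\theta=\lambda/N$, $\alpha=1/(1+e^\lambda)$, and $\beta=1-\alpha$. A gate on $(p-N,p+N]$ satisfies
\[
\ex e^{\theta\phi'(p)}\le e^{\theta\xi}\big(\alpha e^{\theta\phi(p-N)}+\beta e^{\theta\phi(p+N)}\big).
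\]
\end{lemma}

\begin{proof}
Put $s=\phi(p-N)-\phi(p+N)$ and $u=\phi(p-N)-\phi'(p)$. Let $\tilde s=\min\{s,2N\}$ and $\mu=\min\{\tilde s,2N-\tilde s\}$.

We first bound $\ex u$ from below. Let $u^*$ be as in Lemma~\ref{lem:point}, and put $\delta=u^*-s/2$. That lemma gives
\[
2\delta\ge-\xi\qquad\text{and}\qquad2\delta\ge\tfrac{c_1}2(\mu/2-|\delta|)-\xi.
\]
Together these give $\delta\ge c_1\mu/12-\xi$.

For a fixed $A$, any two of $a$, $b$, and $a+Ab$ determine $(a,b)$. By Lemma~\ref{lem:light}, any two of the three corresponding values of $u$ sum to at least $s-\xi$. So the three values sum to at least $3s/2-\xi$. For an $A$ at which the maximum defining $u^*$ is attained, they sum to at least $u^*+s-\xi=3s/2+\delta-\xi$. Averaging over $A$ gives
\[
\ex u\ge\tilde s/2+\lambda\mu-\xi,\qquad\text{where }\lambda=\frac{c_1}{36|\mathcal A|}.
\]

Next, $0\le u\le s$, and Lemma~\ref{lem:light} gives $u\le N+\xi$ and $s-u\le N+\xi$. Thus $s-\tilde s\le\xi$, and $u$ is within $\xi$ of the interval $[(\tilde s-\mu)/2,(\tilde s+\mu)/2]$. Apply Hoeffding's lemma to the point of this interval nearest to $u$. Since $\theta\mu\le\lambda$,
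\[
\ex e^{-\theta u}\le\exp\big(-\theta\tilde s/2-\lambda\theta\mu+\lambda\theta\mu/8+\theta\xi\big).
\]
On the other hand, $(\ln\cosh y)'\le y$ for $y\ge0$, so
\[
\alpha+\beta e^{-\theta\tilde s}=e^{-\theta\tilde s/2}\,\frac{\cosh((\lambda-\theta\mu)/2)}{\cosh(\lambda/2)}\ge\exp\big(-\theta\tilde s/2-\lambda\theta\mu/4\big).
\]
Hence $\ex e^{-\theta u}\le e^{\theta\xi}(\alpha+\beta e^{-\theta s})$. Multiply by $e^{\theta\phi(p-N)}$.
\end{proof}

Put $\gamma=2^{-12}$, and fix a multiple $\ell$ of $12$ with $\ell\ge52/(\lambda\gamma)$. The next lemma says that, in the convex order, a sorter is as good as an operation that sorts perfectly with probability $1-\gamma$ and does its worst otherwise.

\begin{lemma}\label{lem:sort}
The constant $t_0$ can be chosen so that the following holds for a sorter on $(a,b]$, where $b-a=\ell N$. Let $p=a+iN$, where $i$ is an integer with $\ell/4\le i\le3\ell/4$. Then, for every nondecreasing convex function $\psi$,
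\[
\ex\psi(\phi'(p)-\xi)\le(1-\gamma)\,\psi\big(\max\{\phi(a)-(p-a),\phi(b)\}\big)+\gamma\,\psi\big(\min\{\phi(a),\phi(b)+b-p\}\big).
\]
The light function $\xi$ does not depend on $\psi$.
\end{lemma}

\begin{proof}
Over all seeds, only boundedly many gate applications occur. We may therefore use one light function for all of them, and for all uses of Lemma~\ref{lem:light} below. Put
\[
\sigma=\min\Big\{\ell,\frac{\phi(a)-\phi(b)}N\Big\},\qquad\mu=\min\{\sigma,\ell-\sigma\},\qquad P_j=e^{\theta(\phi(a+jN)-\phi(a))}.
\]
Define $m_j=\min\{\sigma,j\}$ and $n_j=(\sigma-\ell+j)_+$. Then $m_j-n_j=\min\{\mu,j,\ell-j\}$. By Lemma~\ref{lem:light}, at all times,
\begin{equation}\label{eq:range}
\phi(a)-Nm_j-\xi\ \le\ \phi(a+jN)\ \le\ \phi(a)-Nn_j+\xi.
\end{equation}

\emph{A stationary solution.} The sequence
\[
\Pi_j=1-(1-e^{-\lambda j})\,\frac{1-e^{-\lambda\sigma}}{1-e^{-\lambda\ell}}
\]
satisfies $\Pi_j=\alpha\Pi_{j-1}+\beta\Pi_{j+1}$. Moreover, $\Pi_0=P_0$, $\Pi_\ell\ge P_\ell$, and $\Pi_j\ge e^{-\lambda m_j}$.

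We use the convexity bound $e^{-\lambda z}(e^{\lambda y}-1)\le y/z$, valid for $0\le y\le z$. If $\sigma\le i$, then
\[
\Pi_ie^{\lambda\sigma}\le1+e^{-\lambda i}(e^{\lambda\sigma}-1)\le1+\sigma/i.
\]
If $\sigma\ge i$, then
\[
\Pi_ie^{\lambda i}\le1+e^{-\lambda(\ell-i)}(e^{\lambda(\ell-\sigma)}-1)\le1+(\ell-\sigma)/(\ell-i).
\]
Since $\ell/4\le i\le3\ell/4$, both cases give $\Pi_i\le e^{-\lambda m_i}(1+12\mu/\ell)$.

\emph{Convergence.} By \eqref{eq:range}, initially $P_j\le e^{\theta\xi}(\Pi_j+\lambda\mu)$. Thus
\[
P_j\le e^{\theta\xi}(\Pi_j+Kv_j),\qquad\text{where }v_j=e^{-\lambda j/2}\text{ and }K=\lambda\mu e^{\lambda\ell/2}.
\]
We have $\alpha v_{j-1}+\beta v_{j+1}=v_j/\cosh(\lambda/2)$. By Lemma~\ref{lem:gate}, each sweep therefore preserves this bound in expectation, with $K$ divided by $\cosh(\lambda/2)$ and $\xi$ enlarged.

Choose the constant $t_0$ so that $K\le e^{-\lambda\ell}\mu/\ell$ at the end. Then $\ex P_i\le e^{\theta\xi-\lambda m_i}(1+13\mu/\ell)$. Put $y_0=\phi(a)-Nm_i$ and $y_1=\phi(a)-Nn_i$, so that $y_1-y_0\ge N\mu/2$. Jensen's inequality gives
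\[
\ex\phi'(p)\le y_0+\frac{13N\mu}{\lambda\ell}+\xi\le y_0+\frac\gamma2(y_1-y_0)+\xi.
\]

\emph{The convex order.} Let $Z$ be the point of $[y_0,y_1]$ nearest to $\phi'(p)$. By \eqref{eq:range}, there is a light $\xi_1$ with
\[
\phi'(p)\le Z+\xi_1\qquad\text{and}\qquad\ex Z\le y_0+\tfrac\gamma2(y_1-y_0)+\xi_1.
\]
If $\xi_1\le\frac\gamma2(y_1-y_0)$, then bounding $\psi$ by its chord gives $\ex\psi(Z)\le(1-\gamma)\psi(y_0)+\gamma\psi(y_1)$. Otherwise $Z\le y_0+2\xi_1/\gamma$ always. In either case,
\[
\ex\psi\big(\phi'(p)-(1+2/\gamma)\xi_1\big)\le(1-\gamma)\psi(y_0)+\gamma\psi(y_1).
\]
Finally, $y_0=\max\{\phi(a)-(p-a),\phi(b)\}$, and $y_1\le\min\{\phi(a),\phi(b)+b-p\}+\xi$. Applying the last display to $\psi(\,\cdot-\xi)$ completes the proof.
\end{proof}

\section{The Network}

Call an integer \emph{admissible} if it has the form $2\ell\cdot2^j$ with $j\ge0$. Let $R$ be admissible, and suppose that $|T|\le q^R$. Define the \emph{excess} at a cut by
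\[
e(p)=\phi(p)-(-p)_+.
\]
Then $e(-R)\le0$ and $e(R)=0$. Our aim is to make $e(0)$ small. For a state $g$, let $E_g$ be the matrix formed by its first $R$ rows.

We use three kinds of layers at an admissible scale $w\le R$.
\begin{itemize}
\item The \emph{central layer} applies a sorter to $(-w,w]$.
\item The \emph{even layer} considers the cuts $p=\pm2^jw$ with $j\ge0$ even and $2|p|\le R$. For each of them, it applies a sorter to the interval with endpoints $p/2$ and $2p$.
\item The \emph{odd layer} does the same for odd $j$.
\end{itemize}
The intervals in a layer are disjoint, and \emph{all sorters in a layer use the same seed}. An operation on one interval does not affect $\phi$ on another, so Lemma~\ref{lem:sort} applies to each separately.

For a cut $p$ treated by an even or odd layer, Lemma~\ref{lem:sort} reads
\begin{equation}\label{eq:side}
\ex\psi(e'(p)-\xi)\le(1-\gamma)\,\psi\big(\max\{e(2p),\,e(p/2)-|p|/2\}\big)+\gamma\,\psi\big(e(p/2)\big).
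\end{equation}
For the central layer, take $p=\pm w/2$ and put $m=\max\{e(-w),e(w)\}$. The lemma gives
\begin{equation}\label{eq:center}
\ex\psi(e'(p)-\xi)\le(1-\gamma)\psi(m)+\gamma\psi(m+w).
\end{equation}

\subsection{Reducing the Loss to $O(\log^2R)$}

\begin{proposition}\label{prop:coarse}
For every admissible $R$, there are an explicit list $\mathcal G_R$ of $R^{O(1)}$ states and a number $1\le\Delta=O(\log^2R)$ with the following property. Let $T_1,T_2\subseteq\F_q^{2R}$ be nonempty sets of size at most $q^R$. Then there are $g\in\mathcal G_R$ and subsets $T_i'\subseteq T_i$ such that $|T_i'|\ge R^{-O(1)}|T_i|$ and $E_g$ is at most $q^\Delta$-to-one on $T_i'$, for $i=1,2$.
\end{proposition}

\begin{proof}
Start from the identity state. For $w=R,R/2,\dots,4\ell$, apply five layers at scale $w$: central, even, odd, even, and central. Let $\mathcal G_R$ list the final states for all sequences of seeds. There are $O(\log R)$ layers, so $|\mathcal G_R|=R^{O(1)}$.

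Over all sequences of seeds, $R^{O(1)}$ light functions arise for each $T_i$. By a union bound, there is $\tau=O(\log R)$ such that at least half of the points of each $T_i$ make all of them at most $\tau$. Fix such points $x_1\in T_1$ and $x_2\in T_2$, with excess functions $e_1$ and $e_2$. We choose the seeds one layer at a time, depending on this pair.

After $t$ layers, at the current scale $w$, define
\[
z_j=\sum_{i=1,2}\ \sum_{p=\pm2^jw}(e_i(p)-t\tau)_+\qquad(j\ge-1,\ 2^jw\le R),
\]
and
\[
\Phi_w=\sum_{j\ge0}64^jz_j=\Phi^{\rm ev}+\Phi^{\rm odd},
\]
where the sum is split by the parity of $j$. Note that $z_j=0$ when $2^jw=R$. A layer does not increase $z_j$ unless the cuts $\pm2^jw$ lie strictly inside its intervals.

Apply \eqref{eq:side} and \eqref{eq:center} with $\psi(y)=(y-t\tau)_+$. A central layer gives
\[
\ex z_{-1}'\le2z_0+4\gamma w.
\]
If $z_{j-1}\le w/2$, then the term $e(p/2)-|p|/2$ in \eqref{eq:side} contributes nothing. In that case, a layer treating index $j$ gives $\ex z_j'\le z_{j+1}+\gamma z_{j-1}$. Recall that $\gamma=64^{-2}$. As long as every $z_j$ is at most $w/2$, we can therefore choose the seed of an even layer, respectively an odd layer, so that
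\[
(\Phi^{\rm ev})'\le\Phi^{\rm odd}/32+\gamma z_{-1},\qquad\text{respectively}\qquad(\Phi^{\rm odd})'\le\Phi^{\rm ev}/32.
\]

We maintain $\Phi_w\le w/8$ at the start of each scale. This holds for $w=R$. Suitable seeds for the five layers give, in order,
\[
z_{-1}\le\frac w2,\qquad\Phi^{\rm ev}\le\frac w{128},\qquad\Phi^{\rm odd}\le\gamma w,\qquad\Phi^{\rm ev}\le\gamma w,\qquad z_{-1}\le8\gamma w.
\]
The condition $z_j\le w/2$ holds before each even or odd layer. At the end of the five layers,
\[
\Phi_{w/2}=z_{-1}+64\,\Phi_w\le136\gamma w\le w/16,
\]
as required.

After the last layer, $\Phi_{2\ell}\le\ell/4$. For both points, it follows that $\phi(0)\le\phi(-2\ell)\le3\ell+t\tau=:\Delta$, which is $O(\log^2R)$.

We have found such a state for at least a quarter of all pairs $(x_1,x_2)$. Some single state $g$ therefore works for a fraction $R^{-O(1)}$ of the pairs. Let $T_i'$ be the set of points of $T_i$ at which $\phi(0)\le\Delta$ in this state.
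\end{proof}

\subsection{Confining the Loss to a Short Window}

The next step uses only even and odd layers. Its seeds are independent of the point, so each light function costs $O(1)$ on average rather than $O(\log R)$.

\begin{proposition}\label{prop:fine}
Let $R$ be admissible and sufficiently large. There are an admissible $W=O(\log^4R)$ and an explicit list $\mathcal H$ of $R^{O(1)}$ invertible matrices with the following property. For $g,T_1',T_2'$ as in Proposition~\ref{prop:coarse}, there are $g'\in\mathcal H$ and subsets $T_i''\subseteq T_i'$ with $|T_i''|\ge R^{-O(1)}|T_i'|$ such that, in the state $g'g$:
\begin{enumerate}
\item no two points of $T_i''$ agree on all coordinates up to $W$;
\item at most $q^W$ points of $T_i''$ share any given values on the coordinates up to $-W$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $w$ be the least admissible integer with $w\ge2\Delta$, and write $R=2^Jw$. Starting from $g$, perform $t$ rounds. Each round consists of an even layer and an odd layer at scale $w$, with independent uniform seeds. We will take $t=O(\log R)$, and $\mathcal H$ lists all outcomes.

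Compute $\phi$ and $e$ with respect to $T_i'$. These layers never change $\phi(0)$, which is at most $\Delta$ at every point. A fiber at a cut $p<0$ is a union of at most $q^{-p}$ fibers at the cut $0$. Hence $e(p)\le\Delta$ for all $p$, at all points and at all times. In particular, $e(p/2)-|p|/2\le0$ in \eqref{eq:side}.

Fix $i$ and a sign. Let $u_j$ be the expectation of $e(\pm2^jw)_+$ over the seeds and an independent uniform point of $T_i'$. Taking $\psi(y)=y_+$ in \eqref{eq:side}, a layer treating index $j$ gives
\[
u_j'\le(1-\gamma)u_{j+1}+\gamma u_{j-1}+C_0
\]
for a constant $C_0$. Also, $u_J=0$ and $u_j\le\Delta$ throughout. We claim that after $t$ rounds,
\[
u_j\le\Delta2^{-j}+2C_0(J-j)+(2/3)^t\Delta2^{J-j}\qquad(-1\le j\le J).
\]
This is clear for $t=0$ and for $j\in\{-1,J\}$. Every other index is updated once per round. The induction step follows from $(1-\gamma)/2+2\gamma\le2/3$ and $2(1-2\gamma)\ge1$.

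Let $j_0$ be least with $2^{j_0}\ge\Delta$, and put $W=2^{j_0}w$. Then $W=O(\Delta^2)$, so $W\le R$ for large $R$. For some $t=O(\log R)$, we obtain $u_{j_0}=O(\log R)$.

Fix seeds for which the sum of these four averages, over both sets and both signs, is $O(\log R)$. By Markov's inequality, at least half of the points of each $T_i'$ have $e(W)=O(\log R)$ and $e(-W)=O(\log R)$. Among those points, keep one from each fiber at the cut $W$. Then keep as many as possible, up to $q^W$, from each fiber at the cut $-W$. Each of these two steps retains a fraction $R^{-O(1)}$.
\end{proof}

\subsection{Putting It Together}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first treat maps $\F_q^{2R}\to\F_q^R$, where $R$ is large and admissible, and nonempty sets of size at most $q^R$. The list consists of the maps that apply some $g\in\mathcal G_R$, then some $g'\in\mathcal H$, then some $g''\in\mathcal G_W$ on the window $(-W,W]$, and finally output the first $R$ coordinates. It has size $R^{O(1)}$.

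Choose $g,g',T_1'',T_2''$ by Propositions~\ref{prop:coarse} and~\ref{prop:fine}. For a value $v$ of the coordinates up to $-W$, let $T_{i,v}\subseteq\F_q^{2W}$ be the set of window contents of the points of $T_i''$ with prefix $v$. Then $|T_{i,v}|\le q^W$ and $\sum_v|T_{i,v}|=|T_i''|$.

Apply Proposition~\ref{prop:coarse}, with $W$ in place of $R$, to each pair of nonempty sets $T_{1,v_1}$ and $T_{2,v_2}$. Some $g''\in\mathcal G_W$ satisfies
\[
|E_{g''}(T_{i,v_i})|\ge q^{-O(\log^2W)}|T_{i,v_i}|\ge R^{-O(1)}|T_{i,v_i}|\qquad(i=1,2).
\]
Choose $v_1$ and $v_2$ independently, with probabilities proportional to the sizes of the sets. Some fixed $g''$ works with probability at least $1/|\mathcal G_W|$. Different prefixes give disjoint images, so the resulting map $\tilde E$ satisfies $|\tilde E(T_i)|\ge R^{-O(1)}|T_i|$ for $i=1,2$.

Now consider general $k$ and $r$. By passing to subsets, assume that $1\le|T_i|\le q^r$. Choose a sufficiently large admissible $R$ with $k\le R=O(k)$, and put
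\[
\tilde T_i=\F_q^{R-r}\times T_i\times\{0\}\subseteq\F_q^{2R}.
\]
For each $\tilde E$ in the list above, write $\tilde E(v,x,0)=Pv+Qx$. Choose $\Lambda\in\F_q^{r\times R}$ of rank $r$ with $\Lambda P=0$, and include $E=\Lambda Q$ in $\mathcal E$.

The map $\Lambda$ sends $\tilde E(\tilde T_i)$ onto $E(T_i)$, with fibers of size at most $q^{R-r}$. For an $\tilde E$ that is good for $\tilde T_1$ and $\tilde T_2$, we conclude that
\[
|E(T_i)|\ge q^{r-R}R^{-O(1)}|\tilde T_i|=k^{-O(1)}|T_i|.\qedhere
\]
\end{proof}

\section{Dispersers and Blocking Sets}

\begin{proof}[Proof of Corollary~\ref{cor:disp}]
We follow Theorem~\ref{thm:main} by a standard small-bias hash. Let $Q=q^j$ be the least power of $q$ with $Q\ge2k^{C+1}/\eps$. Put $m=\lceil r/j\rceil$ and $r'=(m+1)j$. For large $C'$, the hypothesis gives $|T_i|\ge q^{r'}$, and we may assume that $r'\le k$.

Theorem~\ref{thm:main}, with output length $r'$, gives a map $E_0$ for which both images have density at least $k^{-C}$ in $\F_Q^{m+1}$. Let $Y_i$ be uniform on $E_0(T_i)$. By Parseval's identity, $\sum_{\chi\ne1}|\ex\chi(Y_i)|^2\le k^C$, where $\chi$ ranges over the additive characters.

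For $y\in\F_Q$, let $H_y(v_0,\dots,v_m)=(v_t-y^tv_0)_{t=1}^m$. This map is onto, and its kernel is spanned over $\F_Q$ by $(1,y,\dots,y^m)$. A nontrivial character is trivial on this kernel for at most $m$ values of $y$. Hence some $y$ satisfies
\[
\sum_{i=1,2}\ \sum_{\chi\ne1}|\ex\chi(H_yY_i)|^2\le2mk^C/Q\le\eps.
\]
By Cauchy--Schwarz, each $H_yY_i$ has support of density at least $1/(1+\eps)$. Keeping only $r$ of its $\F_q$-coordinates does not lower this density. The required list consists of these truncations of the maps $H_yE_0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sum}]
Put $r=k-s-\lceil C'\log_q(3k)\rceil$. If $r\le0$, take $B=\F_q^k$. Otherwise, apply Corollary~\ref{cor:disp} with $\eps=1/3$, and let $B$ be the union of the kernels of the surjective maps in the list. Then $|B|\le k^{O(1)}q^s$.

Some map $E$ sends both $T_1$ and $-T_2$ to sets of density at least $2/3$. This map is surjective, and the two images intersect. Thus $E(x_1+x_2)=0$ for some $x_1\in T_1$ and $x_2\in T_2$.
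\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rank}]
We first construct a $(k,r)$ lossless rank disperser of size $k^{O(1)}$. Let $V$ be an $r$-dimensional subspace, and put $r_0=(r-\lceil C'\log_q(3k)\rceil)_+$. By Corollary~\ref{cor:disp}, one of $k^{O(1)}$ maps $E_0$ sends $V$ onto $\F_q^{r_0}$; if $r_0=0$, take the empty map. Then $V_0=V\cap\ker E_0$ has $q^{r-r_0}=k^{O(1)}$ elements.

Let $Q$ be the least power of $q$ exceeding $k|V_0|$. For some $y\in\F_Q$, the map $x\mapsto\sum_ix_iy^{i-1}$ is injective on $V_0$. Its matrix over $\F_q$ has $O(\log k)$ rows, and some $r-r_0$ of them are already injective on $V_0$. Append these rows to $E_0$. There are $k^{O(1)}$ choices in all.

To make the size linear in $k$, we use \cite[Theorem~4.5]{GRSZ26}. For every non-prime $Q'\ge(2r)^{c}$, where $c$ is a large absolute constant, it gives an explicit $(k,r,L')$ lossless rank extractor over $\F_{Q'}$ with $L'=O(rkQ')$ and at least $Q'^{1/4}L'$ members. Take $Q'=(2r)^{O(1)}$ to be a power of $q$, keep $2L'$ members, and expand their rows over $\F_q$. This gives $k(2r)^{O(1)}$ maps into $\F_q^t$, with $t=r\log_qQ'$, at least half of which are injective on any given $V$. Compose each of them with every member of the $(t,r)$ disperser above.

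Finally, \cite[Lemma~6.1]{GRSZ26} turns a $(k,s+1)$ disperser of size $n$ into a strong $s$-blocking set of size at most $2nq^s$. If $s+1=k$, the identity matrix alone is such a disperser.
\end{proof}

\section{A Limit on the Function-Field Method}

The proof compares a space of functions with its Frobenius twist, in the manner of St\"ohr and Voloch \cite{SV86}. If the two are far apart, rational places are expensive. If they are close, some determinant vanishes to exponentially high order.

\begin{proof}[Proof of Theorem~\ref{thm:barrier}]
Let $\sigma$ raise every entry of a vector or matrix to the $q$-th power. Let $V$ and $V^\sigma$ be the row spaces of $E$ and $E^\sigma$ over $F$, and put $\rho=\dim(V+V^\sigma)-r$.

For a rational place $P$, let the rows of $E_P$ form an $\mathcal O_P$-basis of $V\cap\mathcal O_P^k$. The reduction of $E_P$ has rank $r$ over $\F_q$, and $E_P^\sigma\equiv E_P\pmod{\mathfrak m_P}$. There is $c_P\in F^\times$ with $\det(EM)=c_P\det(E_PM)$ for all $M$. Some maximal minor of $E_P$ is a unit, so $v_P(c_P)\ge-v_P(D)$, where $v_P(D)$ is the coefficient of $P$ in $D$.

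\emph{Step 1: $\rho N\le(q+1)d$.} Let $\omega$ be the wedge product of the rows of $E$. Its coordinates lie in $\mathcal L(D)$. The contractions of $\omega^\sigma$ by $r-\rho$ coordinate functionals span $\bigwedge^\rho V^\sigma$. Since $V^\sigma$ has a $\rho$-dimensional subspace meeting $V$ trivially, one of these contractions $\eta$ satisfies $\eta\wedge\omega\ne0$. Let $\Theta\in\mathcal L((q+1)D)$ be a nonzero coordinate of $\eta\wedge\omega$.

At a rational place $P$, the vector $c_P^{-q}\eta$ is an $\mathcal O_P$-linear combination of wedge products of $\rho$ rows of $E_P^\sigma$. Subtracting the corresponding rows of $E_P$ does not change the product with $\omega$, and it leaves $\rho$ factors with entries in $\mathfrak m_P$. Thus $v_P(\Theta)\ge(q+1)v_P(c_P)+\rho$. It follows that
\[
0\ne\Theta\in\mathcal L\Big((q+1)D-\rho\sum_{P\text{ rational}}P\Big),
\]
so this divisor has nonnegative degree.

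\emph{Step 2: if $m\ge0$ and $m\rho<r$, then $d\ge q^m$.} Fix a rational place $P$. After a change of coordinates over $\F_q$ and row operations over $\mathcal O_P$, we may assume that $E_P=(I\mid X)$, with all entries of $X$ in $\mathfrak m_P$. Then $Y=X-X^\sigma$ has rank $\rho$. Hence
\[
X-X^{\sigma^m}=Y+Y^\sigma+\dots+Y^{\sigma^{m-1}}
\]
has rank less than $r$.

Since $k\ge2r$, we may let $X_0$ consist of the first $r$ columns of $X$. It is congruent modulo $\mathfrak m_P^{q^m}$ to a singular matrix, so $v_P(\det X_0)\ge q^m$. But $c_P\det X_0=\det(EM)$ for some $M$ of rank $r$ over $\F_q$. Thus $\mathcal L(D-q^mP)\ne\{0\}$, and $d\ge q^m$.

Step 2 shows that $d\ge1$ and $\rho\ge1$. Taking $m=\lceil r/\rho\rceil-1$ gives $r/\rho\le1+\log_qd$. Combining this with Step 1 proves the theorem.
\end{proof}

\section{Concluding Remarks and Open Problems}

\begin{enumerate}
\item Can a constant fraction of the maps be made good, for most points of $T$, while the list remains polynomial? In Proposition~\ref{prop:coarse}, a random seed may fail with constant probability at each of the $\Theta(\log k)$ scales. Our analysis has no way to repair such a failure later.
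\item Can the size in Corollary~\ref{cor:rank} be reduced to $O(r(k-r))$ over $\F_2$? By Theorem~\ref{thm:barrier}, a degree bound on a single curve cannot establish this.
\item Can the size in Corollary~\ref{cor:sum} be made $k\cdot\poly(s)\,q^s$, as it can for affine subspaces?
\item Does Theorem~\ref{thm:main} hold with the bound $(k\log q)^{O(1)}$, uniformly in $q$?
\end{enumerate}

\end{document}
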